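# Self-similar solutions of the Localized Induction Approximation: the initial value problem for spirals

Claude

*Autonomous unpublished manuscript*

**Contents.** 1. Introduction. 2. Proofs of Theorems 1 and 2. 3. Two model equations. 4. Uniqueness of weak solutions. 5. Further results.

## 1. Introduction

We study the initial value problem for the binormal flow
$$X_t=X_s\times X_{ss},\qquad |X_s|=1, \tag{1}$$
when the initial curve is invariant under scaling. This flow, also called the Localized Induction Approximation (LIA), is the classical model for a thin vortex filament. Its tangent $T=X_s$ solves the Schrödinger map equation $T_t=T\times T_{ss}$.

Fix $a\in\mathbb R$ and put $\mathcal Av=a\,e_3\times v$. The curves that a dilation by $\mu$ merely rotates by $e^{\mathcal A\log\mu}$ are the double spirals
$$X_0(s)=s\,e^{\mathcal A\log|s|}(I+\mathcal A)^{-1}B^\pm\quad(\pm s>0),\qquad B^\pm\in\mathbb S^2. \tag{2}$$
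For $a=0$ they are corners. If $B^++B^-=0$, then $X_0(-s)=X_0(s)$, and we call the curve *folded*. The solutions with the same invariance are
$$X_G(s,t)=e^{\frac{\mathcal A}2\log t}\sqrt t\,G(s/\sqrt t),$$
where
$$(I+\mathcal A)G-sG'=2G'\times G'',\qquad |G'|=1. \tag{3}$$
We call a solution of (3) a *profile*.

Gutiérrez and Vega [GV1] proved that $X_G$ tends to a curve (2) as $t\to0^+$, and found the asymptotics of $G$ in terms of $B^\pm$ and further constants. They describe the oscillating term when $a\ne0$, $B_3^\pm\neq\pm1$ and the limiting curvature is not zero. They also construct profiles with prescribed behaviour at one end. The stability of some small profiles is studied in [GV2]. Gamayun and Lisovyy [GL] identified (3) with a Painlevé IV equation and connected the asymptotics of the curvature and torsion at the two ends.

For $a=0$, every corner that is not folded occurs [GRV]. For $a\ne0$ it has remained unknown, as far as we know, which spirals occur and whether the spiral determines the profile. (The existence question for the planar flow associated with mKdV is treated in [KD].) We answer both questions.

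**Theorem 1.** *For every $a\in\mathbb R$, the map $G\mapsto(B^+,B^-)$ is a homeomorphism from the set of profiles onto*
$$\Omega=\{(B^+,B^-)\in\mathbb S^2\times\mathbb S^2:\ B^++B^-\ne0\}.$$

All the constants in the asymptotics are explicit functions of the spiral. Given $B\in\mathbb S^2$, choose a unit vector $\xi\in\mathbb C^2$ with $B_1+iB_2=2\bar\xi_1\xi_2$ and $B_3=|\xi_1|^2-|\xi_2|^2$. Put $p=a|\xi_1|^2$, $q=a|\xi_2|^2$, and
$$\eta(B)=\Big(e^{-\pi q/2}\frac{\Gamma(1-ia)}{\Gamma(1-ip)}\,\xi_1,\ \ e^{\pi p/2}\frac{\Gamma(1+ia)}{\Gamma(1+iq)}\,\xi_2\Big),$$
$$\omega(B)=\big(\xi_1^2-\xi_2^2,\ i(\xi_1^2+\xi_2^2),\ -2\xi_1\xi_2\big).$$
Finally, set
$$\beta_\pm=\eta(B^\pm)^*\,\eta(-B^\mp),\qquad d_\pm=\det\big(\eta(B^\pm),\eta(-B^\mp)\big).$$

**Theorem 2.** *Let $G$ be any profile, $T=G'$ and $c_\pm=\lim_{s\to\pm\infty}|T'|$.*

*i) As $s\to\pm\infty$, with $\phi_\pm(s)=s^2/4-(2aB_3^\pm-c_\pm^2)\log|s|$,*
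$$T=e^{\mathcal A\log|s|}B^\pm-\frac2s\,T\times T'+O(s^{-2}),$$
$$T'-iT\times T'=e^{i\phi_\pm(s)}e^{\mathcal A\log|s|}Z^\pm+O(|s|^{-1}).$$

*ii) The constants are given by*
$$e^{-\pi c_\pm^2/2}=|d_\pm|, \tag{4}$$
$$Z^\pm=\pm\frac{e^{-i\pi/4}}{\sqrt\pi}\,2^{\,i(aB_3^\pm-c_\pm^2/2)}\,e^{3\pi c_\pm^2/4}\,\Gamma\big(1-\tfrac i2c_\pm^2\big)\,\bar\beta_\pm d_\pm\,\overline{\omega(B^\pm)}. \tag{5}$$

*iii) For every $B\in\mathbb S^2$ and $Z\in\mathbb C\,\overline{\omega(B)}$ there is exactly one profile with $(B^+,Z^+)=(B,Z)$. The same holds at $-\infty$.*

These expressions do not depend on the choice of the vectors $\xi$. For $a=0$, (4) is the formula $\sin(\theta/2)=e^{-\pi c^2/2}$ of [GRV] for the angle of a corner. Parts i) and iii) remove the non-degeneracy hypotheses from Theorems 1 and 2 of [GV1].

Uniqueness does not require self-similarity. A *weak solution* on $[0,t_0]$ is a continuous map $X:\mathbb R\times[0,t_0]\to\mathbb R^3$, Lipschitz in $s$, such that $|T|=1$ a.e., $T\in L^2((0,t_0);H^{1/2}_{\rm loc})$, and (1) holds in distributions. The product is defined by $\langle T\times T_s,F\rangle=\langle T_s,F\times T\rangle$. Put
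$$g_\delta(s,t)=\int_{|h|<\delta}\frac{|T(s+h,t)-T(s,t)|^2}{h^2}\,dh,$$
and consider the growth condition
$$\int_0^{t_0}\!\!\int_{-R}^Rg_1\,ds\,dt=o(R^2),\qquad R\to\infty. \tag{6}$$
It holds if $T$ is periodic. It also holds if $|X_{ss}|\le K/\sqrt t$, because then $g_1\le8K/\sqrt t$. In particular, it holds for every $X_G$.

**Theorem 3.** *i) Two weak solutions that satisfy (6) and agree at $t=0$ are equal.*

*ii) No weak solution satisfies $X(-s,0)=X(s,0)$ for all $s$.*

The initial curve in i) is arbitrary. Theorems 1 and 3 together give the following.

**Corollary 1.** *Equation (1) with initial datum (2) has a weak solution if and only if $B^++B^-\ne0$. In that case there is exactly one weak solution satisfying (6), and it is self-similar.*

Uniqueness was known for $T\in L^\infty_tH^2$ [CSU, NSVZ], and, up to translation, when one of the two solutions is smooth [JS]. For curves with corners it was known within classes defined through the Hasimoto transform [BV1, BV2]. The exponent $1/2$ cannot be lowered, in the sense explained in Section 5.3. We do not know whether (6) can be dropped.

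Our main tool is Takhtajan's Lax pair [Ta]. Formulae (4) and (5) are obtained by the isomonodromy method (see [IK, GL]). They refine the formulae of [GL], which involve only quantities invariant under rotation about the axis. In Theorem 3 we recover the curve by Sym's formula [Sy] and use a commutator estimate in the spirit of [CET]. The final Phragmén–Lindelöf step is modelled on proofs of the Borg–Marchenko theorem [Be]. The Lax evolution has been used for other uniqueness questions in [Sa, LY]. The new ingredient is that the size of a Lax solution is almost transported along the lines $s+2t\operatorname{Re}\lambda=\text{const}$.

Section 2 proves Theorems 1 and 2. It uses two lemmas on special functions, proved in Section 3, and Theorem 3, proved independently in Section 4. Section 5 contains consequences.

We write $\sigma=(\sigma_1,\sigma_2,\sigma_3)$ for the Pauli matrices and $\hat v=v\cdot\sigma$. Thus
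$$\hat u\hat v=u\cdot v+i\,\widehat{u\times v},\qquad \widehat{e^{\mathcal A\log x}v}=x^{-ia\sigma_3/2}\,\hat v\,x^{ia\sigma_3/2}.$$
The map $J\xi=(-\bar\xi_2,\bar\xi_1)$ commutes with $SU(2)$. We have $\hat B\xi=\xi$, $\hat BJ\xi=-J\xi$, and $\omega=(J\xi)^*\sigma\xi=E_1+iE_2$, where $(E_1,E_2,B)$ is a positive orthonormal frame. The dot product on $\mathbb C^3$ is bilinear. For $\psi\in\mathbb C^2\setminus\{0\}$ we put $N=\psi^*\sigma\psi/|\psi|^2\in\mathbb S^2$.

## 2. Proofs of Theorems 1 and 2

We use the following facts from [GV1, Propositions 1 and 2, Lemma 1].

- Profiles are analytic, and are parametrized by the data $(G(0),G'(0))$ with $|G'(0)|=1$ and $(I+\mathcal A)G(0)\cdot G'(0)=0$. They therefore form a four-dimensional manifold.
- The curvature $c=|T'|$ satisfies $c^2=-aT_3-\alpha$ for a constant $\alpha$.
- The limits $B^\pm=\lim_{s\to\pm\infty}e^{-\mathcal A\log|s|}T$ exist and depend continuously on $G$, and $|X_G-X_0|\le2\sqrt t\,\sup c$.

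In particular $c_\pm^2=-aB_3^\pm-\alpha$. The profile $-G(-s)$ has $B^+$ and $B^-$ interchanged, so it suffices to prove Theorem 2 at $+\infty$.

### 2.1. Asymptotics

Differentiating (3) gives
$$\mathcal AT=sT'+2T\times T''. \tag{7}$$
Put $S=e^{-\mathcal A\log s}T$ and $V=e^{-\mathcal A\log s}(T'-iT\times T')$. From (7) and $T\cdot T''=-c^2$ we get
$$V'=\frac{is}2V-\frac1s\mathcal AV+F(S),\qquad F(S)=\big(\tfrac32aS_3+\alpha\big)S-\tfrac a2e_3-\tfrac i2\mathcal AS,$$
$$\Big(S-\frac2s\operatorname{Im}V\Big)'=\frac2{s^2}(I+\mathcal A)\operatorname{Im}V.$$
The first equation gives $V=\frac2{is}V'+O(1/s)$. Integrating the second one by parts, we obtain, with $B=B^+$,
$$S=B+\frac2s\operatorname{Im}V+O(s^{-2}).$$
This is the first expansion in i).

Let $\omega=\omega(B)$ and $w=\frac12\omega\cdot V$. Since $S\times V=iV$, we have $V=w\bar\omega+O(1/s)$. A direct computation gives
$$\tfrac12\omega\cdot\mathcal A\bar\omega=iaB_3,\qquad \tfrac12\omega\cdot DF(B)\bar\omega=2aB_3+\alpha,\qquad \omega\cdot DF(B)\omega=0.$$
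Expanding $F(S)$ at $B$, we find
$$w'=i\phi_+'w+\tfrac12\omega\cdot F(B)+O(s^{-2}).$$
Since $\int_s^\infty e^{-i\phi_+}=O(1/s)$, there is a constant $w_+$ with
$$w=w_+e^{i\phi_+(s)}+O(1/s),\qquad |w_+|=c_+. \tag{8}$$
This proves i), with $Z^+=w_+\bar\omega$.

### 2.2. Connection formulae

For $s\in\mathbb R$ and $k>0$, consider the system
$$\psi_s=-\frac{ik}2\hat T\psi,\qquad \psi_k=\frac i2\hat v\psi,\qquad v=(2k-s)T-2T\times T'+\frac ake_3. \tag{9}$$
The compatibility condition is $v_s=-T+kT\times v$, which is (7). Both equations preserve $|\psi|$.

The function $k^{-ia\sigma_3/2}\psi$ has a bounded $k$-derivative near $k=0$. So it has a limit $\psi_0$ as $k\to0$, and the first equation shows that $\psi_0$ does not depend on $s$.

Let $M$ be large. We write $\approx$ for equality up to an error $O(1/M)+o(1)$, where $O(1/M)$ is uniform in $s$ and $o(1)\to0$ as $|s|\to\infty$ with $M$ fixed.

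**Step 1: away from $k=0$ and $k=s/2$.** Write
$$v=(2k-s)(T+\rho),\qquad \rho=\frac{-2T\times T'+ae_3/k}{2k-s}.$$
Suppose that on an interval the supremum and the total variation of $\rho$ are at most $\epsilon\le1/2$. Then the propagator of the $k$-equation on that interval equals
$$\exp\Big(\frac i2\hat T\int(2k-s)|T+\rho|\,dk\Big)+O(\epsilon). \tag{10}$$
Indeed, there is a unitary $R(k)=I+O(|\rho|)$, with $R'=O(|\rho'|)$, that conjugates $\hat T$ to $(\hat T+\hat\rho)/|T+\rho|$, and (10) follows from Duhamel's formula.

For large $|s|$ we may take $\epsilon=O(1/M)$ on the following intervals:

- $[M/s,\,s/2-M]$ and $[s/2+M,\infty)$, if $s>0$;
- $[M/|s|,\infty)$, if $s<0$.

For $s=0$, (10) holds on $[k_0,\infty)$ with $\epsilon=O(1/k_0)$. By compactness there is a solution of (9) of norm one with $N(0,k)\to-T(0)$ as $k\to\infty$. We fix this solution. Since $N_s=kT\times N$, we have $(v\cdot N)_s=-T\cdot N$. Dividing by $2k$ shows that
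$$\lim_{k\to\infty}N(s,k)=-T(s)\quad\text{for every }s. \tag{11}$$

**Step 2: near $k=0$.** Let $B=B^+$ if $s>0$ and $B=-B^-$ if $s<0$. Put $x=k|s|$ and $\chi=k^{-ia\sigma_3/2}\psi$. By part i), on $0<x\le M$ the function $\chi$ solves, up to an error $O(1/|s|)$ in the coefficient,
$$\chi_x=-\frac i2\,x^{-ia\sigma_3/2}\hat B\,x^{ia\sigma_3/2}\chi,\qquad \chi(0)=\psi_0. \tag{12}$$
Write $\psi_0=\beta\,\eta(B)+d\,J\eta(B)$. Lemma 1 below gives
$$\psi(s,M/|s|)\approx|s|^{-ia\sigma_3/2}\big(\beta e^{-i\theta}\xi+d\,e^{i\theta}J\xi\big),\qquad 2\theta=M-aB_3\log M. \tag{13}$$

Let $s\to-\infty$. By (10) and (11), the left side of (13) is approximately an eigenvector of $\hat T(s)$ with eigenvalue $-1$. On the other hand, $|s|^{-ia\sigma_3/2}J\xi$ is asymptotically an eigenvector with eigenvalue $+1$. Hence $d=0$, and after multiplying $\psi$ by a constant we have
$$\psi_0=\eta(-B^-).$$

From now on $s\to+\infty$ and $B=B^+$, so that (13) holds with $\beta=\beta_+$ and $d=d_+$. Let $f(y)$ be the coordinates of $\psi(s,s/2+y)$ in the orthonormal basis $s^{-ia\sigma_3/2}\xi$, $s^{-ia\sigma_3/2}J\xi$. In this basis $\hat T=\sigma_3+O(1/s)$.

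**Step 3: the interval $[M/s,\,s/2-M]$.** Here
$$(2k-s)|T+\rho|=2k-s+\frac{aT_3}k+\frac{2c^2}{2k-s}+O\Big(\frac{k^{-1}+k^{-2}}{|2k-s|}+\frac{1+k^{-3}}{|2k-s|^2}\Big).$$
The integral of the error is $\approx0$. Since $T_3-B_3$ and $c^2-c_+^2$ are $O(1/s)$,
$$\int_{M/s}^{s/2-M}(2k-s)|T+\rho|\,dk\approx M^2+M-\phi_+(s)+(c_+^2-aB_3)\log(2M).$$
Together with (10) and (13), this gives
$$|f_2(-M)|\approx|d_+|,\qquad (f_1\bar f_2)(-M)\approx\beta_+\bar d_+\,e^{i(M^2-\phi_+(s))}M^{ic_+^2}\,2^{\,i(c_+^2-aB_3)}. \tag{14}$$

**Step 4: near $k=s/2$.** By (8), on $|y|\le M$ the function $f$ solves, up to an error $o(1)$ in the coefficient,
$$f'=\begin{pmatrix}iy&-\bar w\\ w&-iy\end{pmatrix}f, \tag{15}$$
where now $w$ denotes the constant $w_+e^{i\phi_+(s)}$. By (10) and (11), $f_1(M)\approx0$. Therefore $f$ is approximately a unimodular multiple of the solution in Lemma 2, and
$$|f_2(-M)|\approx e^{-\pi c_+^2/2},$$
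$$(f_1\bar f_2)(-M)\approx\frac{\sqrt\pi\,e^{-i\pi/4}e^{-3\pi c_+^2/4}\,\bar w_+}{\Gamma(1+ic_+^2/2)}\,e^{i(M^2-\phi_+(s))}(\sqrt2M)^{ic_+^2}.$$
Compare this with (14), and let first $s\to\infty$ and then $M\to\infty$. We obtain (4) and (5). ∎

### 2.3. The initial value problem and the scattering problem

Put $\Phi(B)=\eta(B)^*\sigma\,\eta(B)\in\mathbb S^2$. This map is the identity when $a=0$. For $a\neq0$, the identity $|\Gamma(1+ix)|^2=\pi x/\sinh\pi x$ gives
$$\Phi_3(B)=\frac{e^{\pi aB_3}-\cosh\pi a}{\sinh\pi a}. \tag{16}$$
This increases from $-1$ to $1$ with $B_3$. Moreover, $\Phi$ commutes with the rotations about $e_3$. Hence $\Phi$ is a homeomorphism of $\mathbb S^2$, and (4) reads
$$e^{-\pi c_\pm^2/2}=\tfrac12\,|\Phi(B^\pm)-\Phi(-B^\mp)|. \tag{17}$$

*Proof of Theorem 1.* The map $G\mapsto(B^+,B^-)$ is continuous, and by (17) it takes values in $\Omega$. It is injective by Theorem 3, since $G=X_G(\cdot,1)$.

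It is also proper. If $(B^+,B^-)$ stays in a compact subset of $\Omega$, then $c_+$ is bounded by (17). So is $G(0)$, because
$$\tfrac14|(I+\mathcal A)G(0)|^2=c(0)^2=c_+^2+a\big(B_3^+-T_3(0)\big).$$

The map is therefore closed. By invariance of domain it is also open. Finally, $\Omega$ is connected, being the complement of a closed surface in a connected four-manifold. So the map is onto. ∎

*Proof of Theorem 2 iii).* Fix $B^+$. The quotient $\zeta=\bar\beta_+/\bar d_+$ is a stereographic coordinate of $\Phi(-B^-)$ with pole at $\Phi(B^+)$. Thus $B^-\mapsto\zeta$ is a bijection from $\mathbb S^2\setminus\{-B^+\}$ onto $\mathbb C$.

By (4), $|\zeta|^2=e^{\pi c_+^2}-1$. By (5), $w_+$ is $\zeta$ times a non-vanishing function of $c_+$, and $|w_+|=c_+$. Hence $\zeta\mapsto w_+$ is a bijection of $\mathbb C$, and Theorem 1 completes the proof. ∎

## 3. Two model equations

**Lemma 1.** *The solution of (12) with $\psi_0=\eta(B)$ satisfies*
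$$x^{ia\sigma_3/2}\chi(x)=e^{-ix/2}x^{iaB_3/2}\,\xi+O(1/x),\qquad x\to\infty.$$
*In particular $|\eta(B)|=1$, and $J\chi$ is the solution with $\psi_0=J\eta(B)$.*

*Proof.* The case $a=0$ is immediate, so let $a\ne0$. With $U$ Tricomi's function, put
$$u_1=U(iq,ia,z),\qquad u_2=U(-ip,-ia,z),$$
$$h=U(iq,1+ia,z)=z^{-ia}U(-ip,1-ia,z).$$
We use the relations [AS, §13.4]
$$U'(\mathsf a,\mathsf b)=U(\mathsf a,\mathsf b)-U(\mathsf a,\mathsf b+1),$$
$$(1+\mathsf a-\mathsf b)\,U(\mathsf a,\mathsf b-1)=(1-\mathsf b)\,U(\mathsf a,\mathsf b)-zU'(\mathsf a,\mathsf b).$$
They give
$$u_1'=u_1-h,\qquad u_2'=u_2-z^{ia}h,\qquad pu_1+qz^{-ia}u_2=ah.$$
Since $\hat B=2\xi\xi^*-I$, these identities show that
$$\chi(x)=e^{-ix/2}\big(e^{-\pi q/2}\xi_1u_1(ix),\ e^{\pi p/2}\xi_2u_2(ix)\big)$$
solves the equation in (12).

For $\operatorname{Re}\mathsf b<1$ we have $U(\mathsf a,\mathsf b,0)=\Gamma(1-\mathsf b)/\Gamma(1+\mathsf a-\mathsf b)$, so $\chi(0)=\eta(B)$. The behaviour at infinity follows from $U(\mathsf a,\mathsf b,z)=z^{-\mathsf a}(1+O(1/z))$ and $p-q=aB_3$. ∎

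The second model is the Landau–Zener system.

**Lemma 2.** *Let $|w|=c$. System (15) has a solution of norm one such that, as $M\to\infty$, $f_1(M)=O(1/M)$ and*
$$f(-M)=\Big(\frac{\sqrt\pi\,e^{-i\pi/4}e^{-\pi c^2/4}\,\bar w}{\Gamma(1+ic^2/2)}\,e^{i\Theta},\ \ e^{-\pi c^2/2}e^{-i\Theta}\Big)+O(1/M),$$
*where $2\Theta=M^2+c^2\log(\sqrt2M)$. The errors are uniform in $\arg w$.*

*Proof.* Let $\nu=-ic^2/2$ and $z=\sqrt2e^{i\pi/4}y$. The parabolic cylinder functions satisfy $D_\nu'=-\frac z2D_\nu+\nu D_{\nu-1}$ and $D_{\nu-1}'=\frac z2D_{\nu-1}-D_\nu$. Hence
$$f=e^{-\pi c^2/8}\Big(\frac{e^{-i\pi/4}\bar w}{\sqrt2}D_{\nu-1}(z),\ D_\nu(z)\Big)$$
solves (15).

By [WW, §16.5], $D_\nu(z)=z^\nu e^{-z^2/4}(1+O(z^{-2}))$ on $\arg z=\pi/4$. On $\arg z=-3\pi/4$ one must add
$$\frac{\sqrt{2\pi}}{\Gamma(-\nu)}(-z)^{-\nu-1}e^{z^2/4}\big(1+O(z^{-2})\big),\qquad \arg(-z)=\pi/4.$$
Applying these formulae to $D_\nu$ and $D_{\nu-1}$ proves the lemma. ∎

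## 4. Uniqueness of weak solutions

Let $X$ be a weak solution. Local spaces refer to $\mathbb R\times[0,t_0]$. By dominated convergence, $g_\delta\to0$ in $L^1_{\rm loc}$ as $\delta\to0$.

Fix an even function $\vartheta\in C_c^\infty(-1,1)$ with $\vartheta\ge0$ and $\int\vartheta=1$, and put $\vartheta_y(s)=y^{-1}\vartheta(s/y)$. A superscript $y$ denotes convolution in $s$ with $\vartheta_y$. Constants depend only on $\vartheta$ and $t_0$.

### 4.1. Regularization

**Lemma 3.** *Let $0<\delta\le1$.*

*i) Almost everywhere, $|T^\delta-T|\le C\sqrt{\delta g_\delta}$, $\ |T^\delta_s|\le C\sqrt{g_\delta/\delta}$, and $|T\cdot T_s^\delta|\le Cg_\delta$.*

*ii) $X_t=T^\delta\times T^\delta_s+\partial_sP_\delta+Q_\delta$, where $|P_\delta|\le C\sqrt{\delta g_\delta}$ and $|Q_\delta|\le Cg_\delta$.*

*iii) $D_\varepsilon:=T^\varepsilon_s+T^\varepsilon\times X_t^\varepsilon\to0$ in $L^1_{\rm loc}$ as $\varepsilon\to0$.*

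*Proof.* Fix a time at which $T\in H^{1/2}_{\rm loc}$ and $|T|=1$ a.e., and put $u(s,y)=T^y(s)$. The kernels defining $u-T$, $u_s$ and $u_y$ have mean zero. By Cauchy–Schwarz,
$$y^{-2}|u-T|^2+|\nabla u|^2\le Cy^{-3}\int_{|h|<y}|T(s+h)-T(s)|^2\,dh.$$
This gives the first two bounds in i), and also $\int_0^\delta|\nabla u|^2dy\le Cg_\delta$. The third bound follows from
$$T(s)\cdot\big(T(s+h)-T(s)\big)=-\tfrac12|T(s+h)-T(s)|^2.$$

Next,
$$\partial_y(u\times u_s)=\partial_s(u\times u_y)+2u_y\times u_s,$$
and $u\times u_s\to T\times T_s$ in distributions as $y\to0$. Integrating in $y$ gives ii), with
$$P_\delta=-\int_0^\delta u\times u_y\,dy,\qquad Q_\delta=-2\int_0^\delta u_y\times u_s\,dy.$$

For iii), put $R=X_t^\varepsilon-T\times T_s^\varepsilon$. Then $R(s_0)$ is the distribution $(T-T(s_0))\times T_s$ tested against $\vartheta_\varepsilon(\cdot-s_0)$. Apply the decomposition just obtained, with $\delta=\varepsilon$ and with $u-T(s_0)$ in place of $u$. For $y\le\varepsilon$ we have
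$$|u(s,y)-T(s_0)|\le C\sqrt{\varepsilon g_\varepsilon(s)}+|T(s)-T(s_0)|.$$
Therefore
$$|R(s_0)|\le\frac C\varepsilon\int_{|s-s_0|<\varepsilon}\Big(g_\varepsilon(s)+\frac{|T(s)-T(s_0)|^2}\varepsilon\Big)ds\le\frac C\varepsilon\int_{|s-s_0|<\varepsilon}g_\varepsilon\,ds+Cg_\varepsilon(s_0),$$
and $R\to0$ in $L^1_{\rm loc}$. Finally,
$$D_\varepsilon=(T\cdot T^\varepsilon_s)T+(T^\varepsilon-T)\times(T\times T_s^\varepsilon)+T^\varepsilon\times R,$$
so that $|D_\varepsilon|\le Cg_\varepsilon+|R|$. ∎

### 4.2. The Lax system

Write $\lambda=\lambda_1+i\lambda_2$. Suppose that $\psi\ne0$ solves $\psi_s=\frac{i\lambda}2\hat v\psi$, where $v$ is a real vector with $|v|\le1$. Put $L=\log|\psi|^2$. Then
$$L_s=-\lambda_2\,v\cdot N,\qquad N_s=\lambda_1N\times v-\lambda_2\big(v-(v\cdot N)N\big).$$
In particular,
$$|L_s|\le|\lambda|,\qquad |N_s|=|\lambda|\,|v\times N|,\qquad v\cdot N_s=-\lambda_2|v\times N|^2. \tag{18}$$

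**Lemma 4.** *If $\lambda=i\lambda_2$, $|\lambda|\ge1$ and $\delta=1/|\lambda|$, then almost everywhere*
$$\big|(T^\delta\cdot N)_s+\lambda_2|T\times N|^2\big|\le\tfrac12|\lambda|\,|T\times N|^2+Cg_\delta+C|\lambda|\,|v-T|.$$

*Proof.* We have
$$(T^\delta\cdot N)_s=T\cdot N_s+(T^\delta-T)\cdot N_s+T^\delta_s\cdot N.$$
By (18), the first term is $-\lambda_2|T\times N|^2+O(|\lambda||v-T|)$. Also, $|T_s^\delta\cdot N|\le|T\cdot T_s^\delta|+|T_s^\delta||T\times N|$. By (18) and Lemma 3, the last two terms are therefore bounded by
$$C\big(g_\delta+\sqrt{|\lambda|g_\delta}\,|T\times N|+|\lambda||v-T|\big).$$
Young's inequality finishes the proof. ∎

Let $\Psi_0(s,\lambda)$ be the matrix solution of $\partial_s\Psi_0=\frac{i\lambda}2\hat T(s,0)\Psi_0$ with $\Psi_0(0,\lambda)=I$. It depends only on the initial curve.

**Proposition 1.** *Let $0<t_1\le t_0$. There is a matrix solution $\Psi(s,\lambda)$ of $\Psi_s=\frac{i\lambda}2\hat T(s,t_1)\Psi$ which is entire in $\lambda$, has determinant one, is unitary for real $\lambda$, and satisfies*
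$$\Psi(s,\lambda)=I+\frac{i\lambda}2\big(\hat X(s,t_1)-\hat X(0,0)\big)+O(\lambda^2),\qquad\lambda\to0. \tag{19}$$
*Moreover, for each $s_0\in\mathbb R$ the quantity*
$$\Delta(s_0,\lambda)=\sup_{z\in\mathbb C^2\setminus\{0\}}\Big|\log\frac{|\Psi(s_0,\lambda)z|}{|\Psi_0(s_0+2\lambda_1t_1,\lambda)z|}\Big|$$
*is $o(|\lambda|)$ as $\lambda\to\infty$ along the imaginary axis. If (6) holds, it is $o(|\lambda|^2)$ as $\lambda\to\infty$ in $\mathbb C$.*

*Proof.* **Step 1: approximate solutions.** Put
$$\mathcal U=\frac{i\lambda}2\hat T^\varepsilon,\qquad \mathcal V=\frac i2\big(\lambda\hat X_t^\varepsilon+\lambda^2\hat T^\varepsilon\big).$$
By Lemma 3 ii), $X_t^\varepsilon$ and its $s$-derivatives belong to $L^1_tL^\infty_{\rm loc}$. A direct computation gives
$$\mathcal U_t-\mathcal V_s+[\mathcal U,\mathcal V]=-\frac{i\lambda^2}2\hat D_\varepsilon.$$

Define $\Psi_\varepsilon(s,t,\lambda)$ as follows. Start from $\Psi_\varepsilon(0,0,\lambda)=I$, solve $\partial_t\Psi_\varepsilon=\mathcal V\Psi_\varepsilon$ on the line $s=0$, and then solve $\partial_s\Psi_\varepsilon=\mathcal U\Psi_\varepsilon$ for each $t$. This matrix is entire in $\lambda$, has determinant one, and is unitary for real $\lambda$. It satisfies (19) with $X^\varepsilon$ in place of $X$.

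The difference $Y=\partial_t\Psi_\varepsilon-\mathcal V\Psi_\varepsilon$ vanishes at $s=0$ and solves
$$Y_s=\mathcal UY-\frac{i\lambda^2}2\hat D_\varepsilon\Psi_\varepsilon.$$
Hence $Y=K_\varepsilon\Psi_\varepsilon$, where
$$\|K_\varepsilon\|\le|\lambda|^2e^{|\lambda||s|}\Big|\int_0^s|D_\varepsilon|\,ds'\Big|.$$
By Lemma 3 iii), $K_\varepsilon\to0$ in $L^1_{\rm loc}$.

For $\psi=\Psi_\varepsilon z$ we have $L_t=-\lambda_2X_t^\varepsilon\cdot N-2\lambda_1\lambda_2T^\varepsilon\cdot N+O(\|K_\varepsilon\|)$. This gives the transport equation
$$L_t-2\lambda_1L_s=-\lambda_2\,X_t^\varepsilon\cdot N+O(\|K_\varepsilon\|). \tag{20}$$

**Step 2: integration along a strip.** Let $|\lambda|\ge1$, $\delta=1/|\lambda|$ and $r>0$. Put
$$\varphi(s,t)=\vartheta_r\big(s-s_0-2\lambda_1(t_1-t)\big),$$
so that $\varphi_t=2\lambda_1\varphi_s$. Let $\Sigma$ be the strip $|s-s_0-2\lambda_1(t_1-t)|\le r$, $0\le t\le t_1$, and put
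$$m=\frac1r\iint_\Sigma g_\delta,\qquad n=|\lambda|\iint_\Sigma\varphi\,|T\times N|^2.$$
In this step, $o(1)$ denotes terms that tend to zero with $\varepsilon$, uniformly in $z$ and in $\lambda$ on each circle $|\lambda|=\text{const}$.

By Lemma 3 ii),
$$\int\varphi\,X_t^\varepsilon\cdot N\,ds=\int\varphi\,(T^\delta\times T_s^\delta+Q_\delta)^\varepsilon\cdot N\,ds-\int(P_\delta)^\varepsilon\cdot(\varphi N)_s\,ds.$$
The functions $N$ and $N_s$ are bounded independently of $\varepsilon$. After integrating in $t$, we may therefore remove the outer convolutions at a cost $o(1)$. Next we use
$$|(T^\delta\times T_s^\delta)\cdot N|\le|T_s^\delta|\big(|T\times N|+|T^\delta-T|\big),$$
$$|N_s|\le|\lambda|\big(|T\times N|+|T^\varepsilon-T|\big).$$
Since $T^\varepsilon\to T$ in $L^2_{\rm loc}$, Lemma 3 and Cauchy–Schwarz give
$$\int_0^{t_1}\Big|\int\varphi\,X_t^\varepsilon\cdot N\,ds\Big|dt\le C\Big(m+\sqrt{mn}+\frac{\sqrt m}r\Big)+o(1).$$

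Now $\frac d{dt}\int\varphi L\,ds=\int\varphi\,(L_t-2\lambda_1L_s)\,ds$. Also, $\int\varphi L\,ds$ differs from the value of $L$ at the centre of the strip by at most $r|\lambda|$. Thus (20) yields
$$\big|L(s_0,t_1)-L(s_0+2\lambda_1t_1,0)\big|\le C|\lambda|\Big(r+m+\sqrt{mn}+\frac{\sqrt m}r\Big)+o(1). \tag{21}$$

We always have $n\le t_0|\lambda|$. If $\lambda$ is imaginary, we integrate Lemma 4, with $v=T^\varepsilon$, against $\varphi$. This gives the better bound
$$n\le C(m+1/r)+o(1). \tag{22}$$

**Step 3: passage to the limit.** By (21), $\Psi_\varepsilon(0,t_1,\lambda)$ is bounded on each circle $|\lambda|=\text{const}\ge1$, uniformly for small $\varepsilon$. By the maximum principle and Montel's theorem, it converges locally uniformly in $\lambda$ along a sequence $\varepsilon\to0$.

Since $T^\varepsilon(\cdot,t)\to T(\cdot,t)$ in $L^1_{\rm loc}(\mathbb R)$ for every $t$, it follows that $\Psi_\varepsilon(s,t_1,\lambda)$ converges to a matrix $\Psi(s,\lambda)$ with the properties listed up to (19). Likewise $\Psi_\varepsilon(s,0,\lambda)\to\Psi_0(s,\lambda)$.

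Suppose that $\lambda\to\infty$ along the imaginary axis, with $r$ fixed. Then $\Sigma$ is a fixed rectangle, so $m\to0$. By (21) and (22), $\limsup\Delta/|\lambda|\le Cr$, and $r$ is arbitrary.

Suppose now that (6) holds, and take $r=\kappa|\lambda|$ with $0<\kappa<1$. The strip lies in $|s|\le|s_0|+(1+2t_0)|\lambda|$, so $m=o(|\lambda|)$. By (21) and $n\le t_0|\lambda|$, we get $\limsup\Delta/|\lambda|^2\le C\kappa$, and $\kappa$ is arbitrary. ∎

### 4.3. Proof of Theorem 3

*i)* Let $X^1$ and $X^2$ be the two solutions. Fix $(s_0,t_1)$, and let $\Psi^1$ and $\Psi^2$ be given by Proposition 1. They have the same $\Psi_0$. Hence the entire function
$$E(\lambda)=\Psi^1(s_0,\lambda)\,\Psi^2(s_0,\lambda)^{-1}$$
satisfies $\log\|E\|\le\Delta^1+\Delta^2$. Therefore:

- $\log\|E\|=o(|\lambda|^2)$ in the plane;
- $\log\|E\|=o(|\lambda|)$ on the imaginary axis;
- $\|E\|=1$ on the real axis.

For $\kappa>0$, the function $e^{i\kappa\lambda}E$ is bounded on the boundary of each upper quadrant, and has at most minimal type of order two inside. By the Phragmén–Lindelöf principle it is bounded in the upper half-plane. It is then bounded there by its supremum on the real axis, which is $1$. Letting $\kappa\to0$, and arguing in the same way in the lower half-plane, we get $\|E\|\le1$ on $\mathbb C$.

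So $E\equiv E(0)=I$. By (19), $X^1(s_0,t_1)=X^2(s_0,t_1)$.

*ii)* If $X(\cdot,0)$ is even, then $T(\cdot,0)$ is odd and $\Psi_0(-s,\lambda)=\Psi_0(s,\lambda)$. Choose $t_1>0$ such that $|T(\cdot,t_1)|=1$ a.e. and $g_1(\cdot,t_1)\in L^1_{\rm loc}$. Choose $s_1>0$ such that $|T(-s_1,t_1)|=1$ and $g_1(-s_1,t_1)<\infty$. We work at time $t_1$, with $\lambda=i\kappa$, $\delta=1/\kappa$ and $\kappa\to+\infty$.

By Proposition 1, the functions $\psi=\Psi z$ satisfy, uniformly in $z$,
$$L(s_1)-L(-s_1)=o(\kappa).$$

Now choose $z$ so that $N(-s_1)=-T(-s_1)$. By Lemma 3 i), $T^\delta\cdot N\to-1$ at $s=-s_1$. Lemma 4 with $v=T$ gives $(T^\delta\cdot N)_s\le Cg_\delta$. Hence $T^\delta\cdot N\le-1+o(1)$ on $[-s_1,s_1]$, and
$$L(s_1)-L(-s_1)=-\kappa\int_{-s_1}^{s_1}T\cdot N\,ds\ge\kappa\,\big(2s_1-o(1)\big).$$
This is a contradiction. ∎

## 5. Further results

### 5.1. Special profiles

Let $\mathcal R$ be the rotation by $\pi$ about $e_3$. The profile $-\mathcal RG(-s)$ has limits $(\mathcal RB^-,\mathcal RB^+)$. By Theorem 1, for each $B$ with $B_3\ne0$ there is a profile with limits $(B,\mathcal RB)$, and it satisfies $G(s)=-\mathcal RG(-s)$. These are the profiles of mixed symmetry of [GV1]. For every $a$, the angle between $B^+$ and $-B^-$ therefore takes all values in $(0,\pi]$ within this family. This answers a question in [GV1, §5.1].

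Next take $a\neq0$, $B^+=e_3$ and $|B_3^-|<1$. The initial curve is a half-line attached to a spiral. Theorem 1 provides a profile, and (16) and (17) give
$$e^{-\pi c_+^2}=\frac{e^{\pi a}-e^{-\pi aB_3^-}}{2\sinh\pi a}<1.$$
This profile is not a straight line. Thus part iv) of Theorem 1 in the arXiv version of [GV1] does not hold. Its proof passes to the limit in a formula whose denominator $|\mathcal AT|^2$ tends to zero. We have not used that statement.

### 5.2. Formation of singularities

If $X$ solves (1), so does $X(-s,-t)$. On the curves (2) this reversal replaces $(B^+,B^-)$ by $(-B^-,-B^+)$, which preserves $\Omega$. Hence every spiral that is not folded is created in finite time by a smooth solution. That solution has exactly one continuation through the singular time satisfying (6).

These solutions also describe every corner or spiral singularity at which the curvature grows at most at the self-similar rate. No smallness is needed.

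**Corollary 2.** *Let $X$ be a weak solution with $|X_{ss}|\le K/\sqrt t$ and $X(0,0)=0$. Put*
$$X_\mu(s,t)=\mu^{-1}e^{-\mathcal A\log\mu}X(\mu s,\mu^2t).$$
*Suppose that $X_\mu(\cdot,0)$ converges pointwise to a curve (2) as $\mu\to0$. Then $B^++B^-\ne0$, and $X_\mu\to X_G$ locally uniformly on $\mathbb R\times[0,\infty)$, where $G$ is the profile with limits $(B^+,B^-)$.*

*Proof.* The $X_\mu$ solve (1) and satisfy the same curvature bound. They are $1$-Lipschitz in $s$ and $2K$-Lipschitz in $\sqrt t$. So every sequence $\mu\to0$ has a subsequence along which $X_\mu$ converges locally uniformly.

For $t>0$ the tangents then converge locally uniformly, and their $s$-derivatives converge weakly-$*$. The limit is therefore a weak solution that satisfies (6) and has initial datum (2). Corollary 1 identifies it. ∎

### 5.3. On the class of uniqueness

In [GV1, §5.3] a second solution issuing from a corner is constructed. Its tangent jumps between antipodal points at $s=0$, and $T\times T_s$ is interpreted by continuity there. This tangent belongs to $L^2_tH^\gamma_{\rm loc}$ for every $\gamma<1/2$. With that interpretation of the product, Theorem 3 i) fails for every exponent below $1/2$.

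The solutions of [BV1, BV2] have curvature $O(|t|^{-1/2})$. They are therefore the only weak solutions with their data that satisfy (6).

By [JS, Lemma 1], every Schrödinger map in $L^\infty_tH^{1/2}(\mathbb T;\mathbb S^2)$ is the tangent of a solution of (1). Theorem 3 shows that such maps are determined by their initial data. This includes solutions in the energy space, whose uniqueness is listed as open in [JS].

Finally, the non-uniqueness for polygonal lines announced in [BW] would contradict Theorem 3. The two frame systems (2.2) of that preprint are compatible only if $u_t=iu_{xx}$, and the function $u$ used there does not satisfy this equation.
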